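\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{corollaryB1}{Corollary B.1}
\newtheorem*{corollaryB2}{Corollary B.2}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
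\title{\bf Global smooth rigidity of Anosov actions on tori: the Heisenberg group and arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study smooth group actions on tori that contain one Anosov diffeomorphism. We show that, whatever the acting group, a topological conjugacy between such an action and an affine action without rank-one factors is a $C^\infty$ diffeomorphism. For virtually nilpotent groups a topological conjugacy always exists, so we obtain global smooth rigidity. In particular, for Anosov actions of the discrete Heisenberg group, the local rigidity theorem of Hu, Shi and Wang holds with no smallness assumption. For nilpotent groups the condition on factors is also necessary, up to finite index.
\end{abstract}

\section{Introduction}

The conjugacy between a hyperbolic toral automorphism and a perturbation of it is in general only H\"older. It tends to become smooth when it conjugates a larger group. For higher rank abelian groups, local smooth rigidity is due to Katok and Spatzier \cite{KS} in the Anosov case, and to Damjanovi\'c and Katok \cite{DK} for ergodic actions by toral automorphisms. Following Fisher, Kalinin and Spatzier \cite{FKS}, Rodriguez Hertz and Z.~Wang \cite{RW} proved the global theorem: an Anosov $\Z^k$ action on an infranilmanifold without rank-one factors is smoothly conjugate to an affine action. One may ask how much of this depends on commutativity.

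Hu, Shi and Z.~J.~Wang \cite{HSW} considered the discrete Heisenberg group $\cH$. They showed that every Anosov $\cH$ action on a torus is topologically conjugate to an affine one \cite[Theorem C]{HSW}. By a KAM scheme, they also showed that an ergodic higher rank $\cH$ action by automorphisms is smoothly conjugate to all its $C^l$-small perturbations, for some $l$ depending on the action \cite[Theorem E]{HSW}. Z.~J.~Wang \cite{Wa} extended the latter theorem to finitely generated nilpotent groups. These results do not decide whether the topological conjugacy is smooth far from the linear action. Nor can one apply \cite{RW} to a subgroup, because every abelian subgroup of $\cH$ acts with a rank-one factor.

We answer this question in Theorem A, which makes no assumption on the group. If an Anosov action is topologically conjugate to an affine toral action without rank-one factors, then the conjugacy is smooth. We assume neither irreducibility nor the existence of an invariant volume.

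We then return to nilpotent groups. Theorem B gives global rigidity for their Anosov actions on tori. It implies local rigidity under $C^1$-small perturbations. Theorem C shows that rigidity fails, for a subgroup of finite index, as soon as there is a rank-one factor.

Besides the toral case of \cite{RW}, earlier results of the type of Theorem A include Cawley's theorem \cite{Ca} for non-elementary subgroups of $\SL(2,\Z)$, and the theorem of Brown, Rodriguez Hertz and Wang \cite{BRW} for higher rank lattices. Brown and Shi \cite{BS} linearize certain families of Anosov maps under an assumption on Lyapunov exponents.

Several ideas in our proof come from these works. Wave front sets, and exponential mixing near a Weyl chamber wall, are used in \cite{FKS,RW}. Producing new Anosov elements by Ma\~n\'e's criterion is the strategy of \cite{RW}. Transversality of the foliations of different elements is a key step in \cite{Ca}. We also use generic products in the manner of \cite{AMS,Be}. The new points are a determinant identity that gives transversality in all dimensions, and an approximation argument along a non-periodic sequence of group elements. The latter replaces cocycle rigidity, which is not available for general groups.

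Section \ref{S2} states the results. Sections \ref{S3} and \ref{S4} prepare the proof of Theorem A, which is completed in Section \ref{S5}. Theorems B and C are proved in Section \ref{S6}.

\section{Background and statement of results}\label{S2}

Let $\Gamma$ be a group, not necessarily finitely generated, and let $M$ be a closed $C^\infty$ manifold. An action $\alpha:\Gamma\to\mathrm{Diff}^\infty(M)$ is \emph{Anosov} if $\alpha(a)$ is an Anosov diffeomorphism for at least one $a\in\Gamma$. For an affine action $\rho$ of $\Gamma$ on $\T^N=\R^N/\Z^N$, we write $\bar\gamma\in\GL(N,\Z)$ for the linear part of $\rho(\gamma)$.

We say that $\rho$, or the matrix group $\bar\Gamma$, has a \emph{rank-one factor} if some finite index subgroup of $\bar\Gamma$ preserves a proper subspace of $\Q^N$ and acts on the quotient through a virtually cyclic (possibly finite) group.

\subsection{Smoothness of topological conjugacies}

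\begin{theoremA}
Let $\alpha$ be a $C^\infty$ Anosov action of a group $\Gamma$ on $M$, and let $\rho$ be an affine action of $\Gamma$ on $\T^N$ without rank-one factors. Then every homeomorphism $H:M\to\T^N$ satisfying $H\circ\alpha(\gamma)=\rho(\gamma)\circ H$ for all $\gamma\in\Gamma$ is a $C^\infty$ diffeomorphism.
\end{theoremA}

The hypothesis concerns only quotients. The action may be cyclic on an invariant subtorus.

\begin{example}\label{Ex1}
Let $X,Y\in\SL(3,\Z)$ be commuting matrices such that $X^mY^n$ is hyperbolic for all $(m,n)\ne(0,0)$, and let $Z\in\SL(2,\Z)$ be hyperbolic. Consider the group of all integer matrices
\[
\begin{pmatrix}Z^k&U\\0&X^mY^n\end{pmatrix}
\]
acting on $\T^5$, with $U$ arbitrary. It has no rank-one factor.
\end{example}

\begin{remark}
For general groups the existence of $H$ has to be assumed. In a linear action of a free group, one can perturb a single hyperbolic generator so as to change its eigenvalues at a fixed point. The new action is Anosov and is not smoothly conjugate to an affine one.
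\end{remark}

\subsection{Global rigidity of nilpotent actions}

\begin{theoremB}
Let $\alpha$ be a $C^\infty$ Anosov action of a virtually nilpotent group $\Gamma$ on $\T^N$. If the induced action on $H_1(\T^N,\Z)$ has no rank-one factor, then $\alpha$ is $C^\infty$ conjugate to an affine action. The same holds for any group $\Gamma$ in which some Anosov element generates a subnormal subgroup.
\end{theoremB}

In \cite{HSW} a linear action is called \emph{ergodic higher rank} if there are $h_1,h_2$ such that $h_1^mh_2^n$ is ergodic for all $(m,n)\neq(0,0)$. Such an action has no rank-one factor, since some such product would act trivially on that factor. Hence we have the following global form of \cite[Theorem E]{HSW}.

\begin{corollaryB1}
A $C^\infty$ Anosov action of $\cH$ on $\T^N$ whose action on homology is ergodic higher rank is $C^\infty$ conjugate to an affine action.
\end{corollaryB1}

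For instance, the corollary applies to the $\cH$ action on $\T^9$ obtained by inserting the matrices $X,Y$ of Example \ref{Ex1} into the block construction of \cite[Section 2]{HSW}.

\begin{corollaryB2}
Let $\rho$ be an action of a finitely generated virtually nilpotent group by automorphisms of $\T^N$, with a hyperbolic element and without rank-one factors. Then every $C^\infty$ action that is sufficiently $C^1$ close to $\rho$ on a finite generating set is $C^\infty$ conjugate to $\rho$.
\end{corollaryB2}

The next result is a converse.

\begin{theoremC}
Let $\Gamma\subset\GL(N,\Z)$ be finitely generated, and either nilpotent or completely reducible. Suppose that $\Gamma$ contains a hyperbolic matrix and has a rank-one factor. Then the action of some finite index subgroup has arbitrarily $C^\infty$-small perturbations that are topologically conjugate to it but are not $C^\infty$ conjugate to any affine action.
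\end{theoremC}

\begin{remark}
The local theorems of \cite{HSW,Wa} also cover actions with no hyperbolic element, and the abelian theorem of \cite{RW} also covers infranilmanifolds. We do not treat these two settings.
\end{remark}

\section{Smooth components of the conjugacy}\label{S3}

In Sections \ref{S3}--\ref{S5} we assume the hypotheses of Theorem A, and $a$ denotes an Anosov element.

\subsection{Scheme of the proof}

\noindent\textbf{Step 1.} We introduce two invariant spaces $L$ and $R$. The first records the directions in which $H$ is not smooth, and the second records where its smooth part is degenerate. We show that the stable and unstable parts of $L$ are invariant under the whole group.

\smallskip\noindent\textbf{Step 2.} Assuming $L\ne0$, we construct Anosov elements having an exponent on $L$ or $R$ that is arbitrarily small compared with the size of the element.

\smallskip\noindent\textbf{Step 3.} From such an element we build a sequence that mixes much faster than it contracts in the slow direction. This forces $H$ to be smooth and nondegenerate in that direction, which is a contradiction.

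\subsection{Notation and basic facts}

We write $\gamma$ also for the diffeomorphism $\alpha(\gamma)$. Let $\|\gamma\|$ be the maximum of the norms $\|D\gamma^{\pm1}\|_{C^0}$ and $\|\bar\gamma^{\pm1}\|$. Covectors $\ell\in(\R^N)^*$ are rows, so matrices act on them from the right. The hypotheses pass to finite index subgroups. We may therefore assume that the Zariski closure $G\subset\GL(N,\C)$ of $\bar\Gamma$ is connected. In particular $\det=1$ on $G$.

If $g\in\Gamma$ is Anosov, then $\rho(g)$ is expansive, so $\bar g$ is hyperbolic. We denote the hyperbolic splittings by
\[
TM=E^s_g\oplus E^u_g,\qquad \R^N=V^s_g\oplus V^u_g,
\]
and the projections onto the stable summands by $\Pi_g$ and $\pi_g$. The map $H$ sends stable and unstable leaves of $g$ to affine leaves parallel to $V^s_g$ and $V^u_g$. We use the following known results.

\begin{enumerate}
\item[(F1)] A conjugacy between Anosov diffeomorphisms is H\"older \cite[Theorem 19.1.2]{KH}. We fix $\theta\in(0,1)$ such that $H$ and $H^{-1}$ are $\theta$-H\"older.

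\item[(F2)] Suppose that finitely many $C^\infty$ diffeomorphisms strictly preserve and expand a common unstable cone field, and that their inverses do the same for a complementary stable cone field. Then any sequence $f_1,f_2,\dots$ of them has a stable foliation, tangent to the stable cones. Its local leaves are $C^\infty$ discs that vary continuously in the $C^\infty$ topology \cite[Theorem 6.2.8]{KH}, \cite{HPS}. Since the leaves are contracted exponentially, the chain rule bounds each $C^k$ norm of $f_n\cdots f_1$ on local leaves uniformly in $n$. This applies in particular to a single Anosov diffeomorphism.

\item[(F3)] If a continuous function $u$ is locally constant along the stable leaves of a $C^\infty$ Anosov diffeomorphism, then every covector in its wave front set $\WF(u)$ annihilates the stable bundle. The same holds for unstable leaves. This comes from the leafwise smoothness of the conditional densities of volume \cite{LMM}; see \cite{RT}, or \cite[Lemma 1.9]{BGW} applied to the suspension flow.

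\item[(F4)] A function that is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves is $C^\infty$ \cite{Jo}.

\item[(F5)] If $Dg$ has no nonzero bounded two-sided orbit in $TM$, then $g$ satisfies Axiom A \cite{Mn}. Every $g\in\Gamma$ preserves the fully supported measure $H^{-1}_*\mathrm{Leb}$, so for $g\in\Gamma$ this means that $g$ is Anosov.

\item[(F6)] An absolutely continuous invariant probability measure of a transitive $C^2$ Anosov diffeomorphism has a continuous positive density \cite{LS}.
\end{enumerate}

For $\ell\in(\R^N)^*$, let $H_\ell$ be the composition of $\ell$ with a local lift of $H$ to $\R^N$. It is defined up to an additive constant, and $H_\ell\circ\gamma=H_{\ell\bar\gamma}$ up to a constant. Put
\[
K=\{\ell:\ H_\ell\text{ is }C^\infty\text{ on }M\},\qquad L=K^\perp\subset\R^N .
\]
Thus $H$ is smooth modulo $L$. Let $\Phi_x:T_xM\to\R^N/L$ be its derivative, and set
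\[
\cN_x=\ker\Phi_x,\qquad R(x)=\{\ell\in K:\ d_xH_\ell=0\},\qquad R=\sum_{x\in M}R(x).
\]
The spaces $K$, $L$, $R$ are $\Gamma$-invariant. For $\gamma\in\Gamma$ and Anosov $g$ we have
\begin{equation}\label{eq:Phi}
\Phi\circ D\gamma=\bar\gamma\circ\Phi,\qquad \Phi\circ\Pi_g=\pi_g\circ\Phi .
\end{equation}
The second identity holds because $H$ preserves stable and unstable leaves. Locally, $H$ modulo $L$ is a smooth open map. By Sard's theorem, the open set $O=\{x:\Phi_x\text{ is onto}\}$ is dense.

\subsection{Splitting and transversality}

\begin{lemma}\label{L:split}
If $g$ is Anosov, then $L\cap V^s_g$ and $L\cap V^u_g$ are $\Gamma$-invariant, and their sum is $L$.
\end{lemma}

\begin{proof}
For $0\neq\xi\in T_x^*M$, let $L(x,\xi)$ be the annihilator of the linear space $\{\ell:(x,\xi)\notin\WF(H_\ell)\}$. These subspaces span $L$. They are permuted by $\bar\Gamma$, since wave front sets are natural under diffeomorphisms.

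Suppose that $\xi$ does not vanish on $E^s_g$. If $\ell$ vanishes on $V^s_g$, then $H_\ell$ is constant along stable leaves, so $(x,\xi)\notin\WF(H_\ell)$ by (F3). Hence $L(x,\xi)\subset V^s_g$. If $\xi$ does vanish on $E^s_g$, then it does not vanish on $E^u_g$, and in the same way $L(x,\xi)\subset V^u_g$.

Every $v\in L(x,\xi)$ therefore satisfies $\bar\Gamma v\subset V^s_g\cup V^u_g$. Since $G$ is irreducible as a variety, this orbit lies in one of the two subspaces. So $L$ is the sum of an invariant subspace of $V^s_g$ and an invariant subspace of $V^u_g$.
\end{proof}

For Anosov $g$, define a regular function on $G$ by
\[
\Delta_g(\sigma)=\det(\pi_g+\sigma\pi_g\sigma^{-1}-I)=\det(\pi_g\sigma+\sigma\pi_g-\sigma).
\]
It is a polynomial of degree at most $N$, and $\Delta_g(I)=\pm1$. If $\Delta_g(\sigma)\ne0$, then $\sigma V^u_g\cap V^s_g=0$. The next lemma transfers this transversality to $M$. Superscripts $s$ and $u$ on tangent vectors denote components in $E^s_g$ and $E^u_g$.

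\begin{lemma}\label{L:trans}
Let $g$ be Anosov, $\sigma\in\Gamma$ and $g'=\sigma g\sigma^{-1}$. Then $\det(\Pi_g+\Pi_{g'}-I)=\Delta_g(\bar\sigma)$ at every point of $M$. If this number is nonzero, then
\begin{equation}\label{eq:trans}
|v|\le C_g\,\|\sigma\|^{2N}\,|\Delta_g(\bar\sigma)|^{-1}\,|(D\sigma\,v)^u|\qquad\text{for all }v\in E^u_g .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta=\Pi_g+\Pi_{g'}-I$. By continuity it suffices to compute $\det\Theta$ at a point $x\in O$. By \eqref{eq:Phi}, $\Theta$ preserves $\cN_x$, and on $T_xM/\cN_x\cong\R^N/L$ it induces $\pi_g+\pi_{g'}-I$.

Again by \eqref{eq:Phi}, the restriction of $H$ modulo $L$ to the stable leaf of $g$ is, at $x$, a submersion onto an affine space parallel to $(V^s_g+L)/L$. Its level set through $x$ is locally $H^{-1}(H(x)+L\cap V^s_g)$. This set is therefore a submanifold of dimension $\dim(L\cap V^s_g)$, with tangent space $\cN_x\cap E^s_g$.

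By Lemma \ref{L:split}, $L\cap V^s_{g'}=\bar\sigma(L\cap V^s_g)=L\cap V^s_g$. Hence $\cN_x\cap E^s_{g'}=\cN_x\cap E^s_g$. The same holds for the unstable bundles. So $\Pi_g=\Pi_{g'}$ on $\cN_x$, and the determinant of $\Theta$ on $\cN_x$ is $(-1)^{\dim(L\cap V^u_g)}$. This is also the determinant of $\pi_g+\pi_{g'}-I$ on $L$, which proves the identity.

Now $\|\Theta\|\le C_g\|\sigma\|^2$, so $\|\Theta^{-1}\|\le C_g\|\sigma\|^{2N-2}|\Delta_g(\bar\sigma)|^{-1}$. For $v\in E^u_g$ we have $\Pi_{g'}D\sigma\,v=0$, and thus $\Theta D\sigma\,v=-(D\sigma\,v)^u$. This gives \eqref{eq:trans}.
\end{proof}

\emph{From now until the last paragraph of Section \ref{S5}, we assume that $L\ne0$.} Let $\delta(g)$ be the minimum of $\big|\log|z|\big|$ over the eigenvalues $z$ of $\bar g$ on $L$ and on $R$. The rate in the next lemma does not involve the other eigenvalues.

\begin{lemma}\label{L:rate}
Let $g$ be Anosov and $\kappa=\theta\delta(g)/3$. Then for all $n\ge0$,
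\[
|Dg^nv|\le C_ge^{-\kappa n}|v|\quad(v\in\cN\cap E^s_g),\qquad
|Dg^{-n}v|\le C_ge^{-\kappa n}|v|\quad(v\in\cN\cap E^u_g).
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to prove the first estimate. Write $\delta=\delta(g)$. Let $V'\subset V^s_g$ be the sum of the generalized eigenspaces with $\log|z|\le-\delta$, and let $Y$ be the annihilator of $V'\oplus V^u_g$.

The eigenvalues on $Y$ satisfy $-\delta<\log|z|<0$. They occur neither on $(\R^N)^*/K=L^*$ nor on $R$. Therefore $Y\subset K$ and $Y\cap R=0$. So the functions $H_\ell$, for $\ell$ in a basis of $Y$, define a smooth submersion. They are constant along unstable leaves, so they also define a submersion on each stable leaf.

Let $v\in\cN_x\cap E^s_g$ be a unit vector. By the implicit function theorem, $v$ is the initial velocity of a curve $c:[0,t_0]\to W^s_{g,\mathrm{loc}}(x)$ along which these functions are constant. By compactness, $t_0$ and the $C^2$ bound on $c$ can be taken uniform. Then $H(c(t))-H(x)\in V'$, so for $n\ge1$,
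\[
d(g^nc(t),g^nx)\le Cn^Ne^{-\theta\delta n}.
\]
By (F2) the curves $g^n\circ c$ are uniformly bounded in $C^2$. Taylor's formula gives $t|Dg^nv|\le Cn^Ne^{-\theta\delta n}+Ct^2$. Now take $t=t_0e^{-\theta\delta n/2}$.
\end{proof}

\section{Anosov elements near a wall}\label{S4}

Fix a maximal torus $\mathbf T$ and a system of positive roots in the quotient of $G$ by its unipotent radical. Let $\mathfrak a=\mathrm{Hom}(X^*(\mathbf T),\R)$, where $X^*(\mathbf T)$ is the character group. For $\gamma\in\Gamma$, the semisimple part of the image of $\bar\gamma$ is conjugate to some $t\in\mathbf T$. Let $\lambda(\gamma)\in\mathfrak a$ be the dominant point in the Weyl group orbit of $\chi\mapsto\log|\chi(t)|$.

By the weights of a representation of $G$ we mean the weights of its composition factors, viewed as linear forms $\chi$ on $\mathfrak a$. The numbers $\chi(\lambda(\gamma))$ are the logarithms of the moduli of the eigenvalues of $\gamma$. In an irreducible representation, the highest weight gives the largest of these numbers and the lowest weight gives the smallest.

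For $\mu\in\mathfrak a$, let $\delta(\mu)$ be the minimum of $|\chi(\mu)|$ over the weights of $L$ and of $\R^N/R^\perp$. Then $\delta(\lambda(g))=\delta(g)$. Let $\mathcal C$ be the convex cone generated by $\lambda(\Gamma)$. Replacing $a$ by $a^{-1}$ if necessary, we assume that $L^s=L\cap V^s_a$ is nonzero.

The following lemma is the only place where we use the absence of rank-one factors.

\begin{lemma}\label{L:ray}
There are $\beta\in\mathcal C$ and $t_*>0$ such that the ray $\mu_t=\lambda(a)+t\beta$ has the following properties.
\begin{enumerate}
\item[\rm(i)] $\delta(\mu_t)>0$ for $0\le t<t_*$, and $\delta(\mu_{t_*})=0$.
\item[\rm(ii)] Every nonzero quotient of the $\Gamma$-module $\Q^N$ has a weight that does not vanish at $\mu_{t_*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak s$ be the span of $\mathcal C$, and let $\mathcal C^\circ$ be the interior of $\mathcal C$ in $\mathfrak s$. For an irreducible quotient $Q$ of $\Q^N$, let $Z_Q\subset\mathfrak s$ be the common kernel of its weights. There are only finitely many subspaces $Z_Q$, and none contains $\lambda(a)$.

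\smallskip\noindent\textbf{Claim.} If $Z_Q$ is a hyperplane in $\mathfrak s$, then it does not meet $\mathcal C^\circ$.

Suppose that it does. Let $W$ be an irreducible summand of $Q\otimes\C$. The difference between its highest and lowest weights is nonnegative on $\mathcal C$ and vanishes at a point of $\mathcal C^\circ$. So it vanishes on $\mathfrak s$. Hence all eigenvalues of $\gamma$ on $W$ have the same modulus, whose logarithm is a nonzero homomorphism $\Gamma\to\R$. Since $Z_Q$ is a hyperplane, these homomorphisms are all multiples of a single one, say $\psi$.

The characteristic polynomials on $Q$ have integer coefficients, so only finitely many of them occur on the set $\{|\psi|\le1\}$. Thus $\psi(\Gamma)$ is discrete, and $\ker\psi$ has only finitely many traces on $Q$. By Clifford's theorem $\ker\psi$ acts completely reducibly, and by Burnside's theorem its image is then finite. So $Q$ is a rank-one factor. This contradiction proves the claim.

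\smallskip
By Lemma \ref{L:split}, $L^s$ is invariant. Let $\chi$ be the sum of its weights, so that $\chi(\lambda(\gamma))=\log|\det(\bar\gamma|L^s)|$. Then $\chi(\lambda(a^{-1}))>0$. We can therefore choose $\beta\in\mathcal C^\circ$ with $\chi(\beta)>0$, outside the proper subspaces $Z_Q+\R\lambda(a)$ for which $Z_Q$ has codimension at least two. For $t>0$ the point $\mu_t$ lies in $\mathcal C^\circ$, and it lies in no $Z_Q$.

The weights of $L^s$ are negative at $\mu_0$, and their sum is positive at $\mu_t$ for large $t$. So $\delta(\mu_t)$ vanishes for some $t>0$. Let $t_*$ be the first such $t$.
\end{proof}

\begin{proposition}\label{P:wall}
The point $\mu_{t_*}$ belongs to the closure $\mathcal A$ of the set $\{\lambda(g)/\nu:\ g\in\Gamma\text{ Anosov},\ \nu>0\}$.
\end{proposition}

\begin{proof}
We shall find $c_0>0$ such that, for every Anosov $g$,
\begin{equation}\label{eq:step}
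\lambda(g)+u\beta\in\mathcal A\qquad\text{for }0\le u\le c_0\delta(g).
\end{equation}
By homogeneity and continuity, it follows that $\mu+u\beta\in\mathcal A$ whenever $\mu\in\mathcal A$ and $0\le u\le c_0\delta(\mu)$. The set of $t$ with $\mu_t\in\mathcal A$ is closed and contains $0$, so by Lemma \ref{L:ray}(i) it then contains $t_*$.

Write $\beta=\sum_{i=1}^kt_i\lambda(b_i)$ with $t_i>0$, and put $B=\sum_i t_i\log\|b_i\|>0$. Fix $g$ and $u$. Since $\bar g$ is hyperbolic and $\mathcal A$ is closed, we may discard finitely many values of $u$ and assume that no weight of $\R^N$ vanishes at $\lambda(g)+u\beta$. For $s=(s_0,\dots,s_k)\in\Gamma^{k+1}$, set
\[
m_i=\lfloor ut_in\rfloor,\qquad \sigma=s_0b_1^{m_1}s_1\cdots b_k^{m_k}s_k,\qquad g_n=g^n\sigma .
\]

\noindent\emph{Choice of $s$.} Fix finitely many irreducible representations $W$ of $G$ whose highest weights span $\mathfrak a^*$. Regard $P_W=\mathrm{tr}_W(g_n)$ and $P=\Delta_g(\bar\sigma)$ as functions of $s\in G^{k+1}$. They lie in a finite-dimensional space of regular functions that does not depend on $n$. Fix a norm on this space.

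Finitely many nonzero regular functions on the irreducible variety $G^{k+1}$ are simultaneously nonzero at some point of the Zariski dense set $\bar\Gamma^{k+1}$. By compactness of the unit sphere, we can choose $s$ in a fixed finite subset of $\Gamma^{k+1}$ such that
\[
|P(s)|\ge c\|P\|\qquad\text{and}\qquad |P_W(s)|\ge c\|P_W\|\quad\text{for each of these }W.
\]

Since $G$ spans $\mathrm{End}(W)$, the function $s\mapsto\mathrm{tr}(x_0s_0\cdots x_ks_k)$ is nonzero whenever all $x_i\in\mathrm{End}(W)$ are nonzero. By compactness again,
\[
\|P_W\|\ge c\,\|g^n\|_W\prod_i\|b_i^{m_i}\|_W ,
\]
where $\|\cdot\|_W$ is the operator norm on $W$. So the spectral radius of $g_n$ on $W$ is comparable to this product. It follows that
\begin{equation}\label{eq:limit}
\lambda(g_n)/n\longrightarrow\lambda(g)+u\beta .
\end{equation}
In particular $\bar g_n$ is hyperbolic for large $n$.

The polynomial $P$ has degree at most $N$ in each $s_i$. It takes the value $\pm1$ when $s_0=I$ and $s_i=\bar b_i^{-m_i}$. Hence $\|P\|\ge ce^{-NBun}$. For our choice of $s$ we obtain
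\begin{equation}\label{eq:sigma}
\|\sigma\|\le Ce^{Bun},\qquad |\Delta_g(\bar\sigma)|\ge ce^{-NBun}.
\end{equation}

\noindent\emph{The element $g_n$ is Anosov.} Let $(v_j)_{j\in\Z}$ be a bounded orbit of $Dg_n$, and let $r=\sup_j|v_j|$. Then $(\Phi v_j)$ is a bounded orbit of $\bar g_n$ in $\R^N/L$, so it is zero. Thus $v_j$ and $v_j'=D\sigma\,v_j$ lie in $\cN$. So do their stable and unstable components for $g$, by \eqref{eq:Phi}. Since $v_{j+1}=Dg^nv_j'$, Lemma \ref{L:rate} gives, for all $j$,
\[
|v_j^s|\le C_ge^{-\kappa n}\|\sigma\|\,r,\qquad |(v_j')^u|\le C_ge^{-\kappa n}r .
\]
Consequently
\[
|(D\sigma\,v_j^u)^u|=|(v_j')^u-(D\sigma\,v^s_j)^u|\le C_ge^{-\kappa n}\|\sigma\|^2r.
\]
Applying \eqref{eq:trans} to $v_j^u$ and using \eqref{eq:sigma}, we get
\[
r\le C_g\,e^{((3N+2)Bu-\kappa)n}\,r .
\]
Take $c_0=\theta/(6(3N+2)B)$. If $u\le c_0\delta(g)$, then $(3N+2)Bu\le\kappa/2$, so $r=0$ once $n$ is large. By (F5), $g_n$ is Anosov. Together with \eqref{eq:limit}, this proves \eqref{eq:step}.
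\end{proof}

\section{Smooth rigidity: Proof of Theorem A}\label{S5}

\subsection{An element with a slow direction}

Let $\mu$ be a positive multiple of $\mu_{t_*}$, and let $\Lambda\ge4$ be an integer, such that every weight $\chi$ of $\R^N$ satisfies either $\chi(\mu)=0$ or $1<|\chi(\mu)|<\Lambda/4$. Put
\begin{equation}\label{eq:const}
\tau=\Lambda^{-N},\qquad \tau_1=\frac{\theta\tau}{4N},\qquad \e=\frac{\theta\tau_1}{4(N+2)} .
\end{equation}
By Proposition \ref{P:wall}, there are an Anosov element $g$ and $\nu>0$ with $\lambda(g)/\nu$ so close to $\mu$ that every eigenvalue $z$ of $\bar g$ is either
\[
\text{\emph{slow}:}\quad \big|\log|z|\big|<\e\nu,\qquad\text{or \emph{fast}:}\quad \nu<\big|\log|z|\big|<\Lambda\nu/4 .
\]
By Lemma \ref{L:ray}, every nonzero quotient of the $\Gamma$-module $\Q^N$ carries a fast eigenvalue, and some slow eigenvalue $z_0$ occurs on $L$ or on $R$. These properties also hold for $g^{-1}$, so we may assume $|z_0|<1$. From now on, constants may depend on $g$.

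Write
\[
\R^N=V^{ss}\oplus V\oplus V^u
\]
for the decomposition into the fast stable, slow stable and unstable spaces of $\bar g$. If $z_0$ occurs on $R$, then some covector in $R$ is nonzero on $V$. In that case we fix $x_*\in M$ and $\ell_*\in R(x_*)$ with $\ell_*|V\ne0$.

Let $S\subset(\Q^N)^*$ be the sum of those rational primary components of $\bar g$ whose eigenvalues are all slow. It contains no nonzero $\Gamma$-invariant subspace. But $S$ itself may be nonzero, and then the powers of $g$ mix too slowly for our purpose. We shall correct this by inserting other elements.

\begin{lemma}\label{L:Katz}
If $\eta\in(\Z^N)^*\setminus S$ and $n\ge0$, then $|\eta\bar g^n|\ge c|\eta|^{-N}e^{\nu n}$.
\end{lemma}

\begin{proof}
This is Katznelson's argument \cite{Ka}. The covector $\eta$ has a nonzero component in a rational primary component with a fast eigenvalue. The product of the roots of the corresponding irreducible polynomial is $\pm1$, and $N\e<1$. So this polynomial has a fast root $z$ with $|z|>1$.

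The projections of $\eta$ to the generalized eigenspaces of the roots are Galois conjugate, and hence all nonzero. Their coordinates are algebraic numbers of degree at most $N$, with bounded denominators and with all conjugates $O(|\eta|)$. So the projection corresponding to $z$ has norm at least $c|\eta|^{-N}$. The lemma follows, since $|z|>e^\nu$.
\end{proof}

\subsection{A mixing sequence}

The conditions
\begin{equation}\label{eq:gen}
\Delta_g(\bar s)\ne0,\qquad \bar s(V\oplus V^u)\cap V^{ss}=0
\end{equation}
are Zariski open and hold at the identity. So the elements $s\in\Gamma$ satisfying them have Zariski dense image in $G$. If $\eta\bar s\in S$ for all such $s$, then $\eta\bar\Gamma\subset S$, and so $\eta=0$. Hence there is a finite set $F\subset\Gamma$, containing the identity and consisting of elements that satisfy \eqref{eq:gen}, with
\begin{equation}\label{eq:F}
\bigcap_{s\in F}S\bar s^{-1}=0 .
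\end{equation}
For a large integer $q$, we call the elements $g^qsg^q$, $s\in F$, \emph{letters}.

\begin{lemma}\label{L:cones}
If $q$ is large enough, then every infinite sequence of letters has the following properties. Here $w=f_k\cdots f_1$ denotes the product of its first $k$ letters, for any $k\ge0$.
\begin{enumerate}
\item[\rm(i)] The sequence has a stable foliation $\cW$ as in {\rm(F2)}, transverse to $E^u_g$. The map $H$ sends its leaves to affine leaves parallel to a subspace $E$, with $E\oplus V^u=\R^N$ and $L\cap V^s_g\subset E$.
\item[\rm(ii)] $|\bar wv|\ge e^{-2qk\e\nu}|v|$ for $v\in V\oplus V^u$.
\item[\rm(iii)] There is a subspace $E^{ss}$ such that $\bar wE^{ss}$ and $\bar w(V\oplus V^u)$ are complementary, with angle bounded away from zero uniformly in $k$.
\item[\rm(iv)] If $z_0$ occurs on $R$, then the restrictions of $\ell_*$ to the spaces $\bar w\big(E\cap(V\oplus V^u)\big)$ have norms bounded away from zero.
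\end{enumerate}
\end{lemma}

\begin{proof}
Let $X\oplus X'$ be one of the three splittings
\[
E^s_g\oplus E^u_g,\qquad V^s_g\oplus V^u,\qquad V^{ss}\oplus(V\oplus V^u).
\]
Under $g$, the second summand dominates the first. Every $s\in F$ maps $X'$ to a complement of $X$. This holds by \eqref{eq:gen} for the two linear splittings, and by Lemma \ref{L:trans} for the first splitting.

Fix narrow cones about $X$ and $X'$. For large $q$, the first factor $g^q$ of a letter moves the cone about $X'$ very close to $X'$. Then $s$ leaves it at a definite angle from $X$, and the second factor $g^q$ returns it strictly inside the cone. Norms in this cone are multiplied by at least $c\|g^{-q}|X'\|^{-2}$, where $c$ is independent of $q$. The analogous statements hold for the inverses of the letters and the cone about $X$.

For the first two splittings this is the hypothesis of (F2). Let $E$ be the stable space of the linear sequence. It consists of the vectors whose forward orbits stay in the cone about $V^s_g$. Stable leaves are defined topologically, so they correspond under $H$. The space $L\cap V^s_g$ is invariant by Lemma \ref{L:split}, so it lies in $E$. This proves (i).

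The third splitting gives (ii) for large $q$, because all eigenvalues on $V\oplus V^u$ have modulus strictly greater than $e^{-\e\nu}$. By compactness of the Grassmannian, there is a subspace $E^{ss}$ of dimension $\dim V^{ss}$ whose forward images all stay in the cone about $V^{ss}$. This gives (iii).

Finally, $\bar w(E\cap(V\oplus V^u))$ has dimension $\dim V$ and lies in the cones about both $V^s_g$ and $V\oplus V^u$. If the cones were chosen narrow enough, it is so close to $V$ that (iv) holds.
\end{proof}

Fix such a $q$. For letters $\omega_1,\omega_2,\dots$ to be chosen below, put
\[
n_j=2q\Lambda^j,\qquad w_m=(g^{n_m}\omega_m)\cdots(g^{n_1}\omega_1),\qquad T_m=e^{\nu n_m}.
\]
Since $g^{2q}$ is a letter, the $w_m$ are initial products of one sequence of letters, and $w_m$ involves at most $2\Lambda^m$ of them. By Lemma \ref{L:cones}(ii),
\begin{equation}\label{eq:slow}
|\bar w_mv|\ge T_m^{-2\e}|v|\qquad\text{for }v\in V\oplus V^u .
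\end{equation}
From now on, $m$ ranges over large multiples of $N$.

\begin{lemma}\label{L:freq}
The letters $\omega_j$ can be chosen so that $|\eta\bar w_m|\ge T_m^{\tau}|\eta|^{-N}$ for all nonzero $\eta\in(\Z^N)^*$ and all such $m$.
\end{lemma}

\begin{proof}
Since $S$ is $\bar g$-invariant, \eqref{eq:F} shows that for each nonzero subspace $U\subset(\Q^N)^*$ there is a letter $\omega$ with $U\bar\omega\not\subset S$.

For each multiple $m$ of $N$, we choose $\omega_m,\omega_{m-1},\dots,\omega_{m-N+1}$ in this order. Start with $U_m=S$. Given $U_j$, choose $\omega_j$ with $U_j\bar\omega_j\not\subset S$, or arbitrarily if $U_j=0$, and put
\[
U_{j-1}=(U_j\bar\omega_j\cap S)\,\bar g^{n_{j-1}}.
\]
The dimension drops at each step until it reaches zero. Since $\dim S<N$, we have $U_{m-N+1}=0$.

Given $\eta\ne0$, let $\eta_m=\eta$ and $\eta_{j-1}=\eta_j\bar g^{n_j}\bar\omega_j$, so that $\eta_0=\eta\bar w_m$. If $\eta_m,\dots,\eta_j$ all lie in $S$, then $\eta_j\bar g^{n_j}\in U_j$. So there is a largest $j\le m$ with $\eta_j\notin S$, and it satisfies $j>m-N$.

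Up to that index only slow eigenvalues have acted, so $|\eta_j|\le Ce^{2\e\nu n_m}|\eta|$. Apply Lemma \ref{L:Katz} to $\eta_j\bar g^{n_j}$. The remaining factors decrease norms by a factor of at most
\[
C^m\exp\Big(\frac{\Lambda\nu}4\sum_{i<j}n_i\Big)\le C^me^{\nu n_j/2}.
\]
Therefore
\[
|\eta\bar w_m|\ge C^{-m}|\eta|^{-N}\exp\big(\nu n_j/2-2N\e\nu n_m\big).
\]
Here $n_j\ge4\tau n_m$ and $2N\e\le\tau/2$. Since $m=O(\log n_m)$, the lemma follows.
\end{proof}

Fix this sequence. Let $\varphi_m$ be a fixed smooth probability density on the unit ball of $\R^N$, rescaled to the ball of radius $r_m=T_m^{-\tau/2}$.

\begin{lemma}\label{L:mix}
For every $\theta$-H\"older function $h$ on $\T^N$ and every $y\in\T^N$,
\[
\Big|\int\varphi_m(v)\,h\big(\rho(w_m)(y+v)\big)\,dv-\int_{\T^N}h\Big|\le C\|h\|_{C^\theta}T_m^{-\tau_1}.
\]
\end{lemma}

\begin{proof}
Let $J=T_m^{\tau/(4N)}$. By convolution, approximate $h$ uniformly, within $C\|h\|_{C^\theta}J^{-\theta}=C\|h\|_{C^\theta}T_m^{-\tau_1}$, by a trigonometric polynomial with the same mean and with frequencies $|\eta|\le J$. Its coefficients are $O(\|h\|_{C^\theta})$.

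For each nonzero such frequency, Lemma \ref{L:freq} gives $r_m|\eta\bar w_m|\ge T_m^{\tau/4}$. By rapid decay of the Fourier transform, $|\widehat\varphi_m(\eta\bar w_m)|\le CT_m^{-\tau}$. There are $O(T_m^{\tau/4})$ frequencies, and summing over them proves the lemma.
\end{proof}

\subsection{Smoothness and nondegeneracy in the slow direction}

\begin{proposition}\label{P:L}
The eigenvalue $z_0$ does not occur on $L$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:cones}(iii), $\R^N=E^{ss}\oplus V\oplus V^u$. We show that every covector $\ell$ vanishing on $E^{ss}\oplus V^u$ belongs to $K$. This gives $L\subset E^{ss}\oplus V^u$, so $L\cap V=0$, as required.

The function $H_\ell$ is constant along the unstable leaves of $g$. By (F4), it suffices to show that it is uniformly smooth along $\cW$. The covector $\ell_m=\ell\bar w_m^{-1}$ vanishes on $\bar w_mE^{ss}$. So by \eqref{eq:slow} and Lemma \ref{L:cones}(iii),
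\begin{equation}\label{eq:lm}
|\ell_m|\le CT_m^{2\e}.
\end{equation}

Choose a smooth map $H_0:M\to\T^N$ uniformly close to $H$. Then $H=H_0+h\circ H$, where $h:\T^N\to\R^N$ is $\theta$-H\"older. We lift all maps to universal covers.

Work in a chart in which the local leaves of $\cW$ are graphs over a fixed ball. Let $\Psi_0$ be the graph parametrization of one leaf, and put $y(z)=H(\Psi_0(z))$ for $z$ in a smaller ball. For small $v\in\R^N$, the points $y(z)+v$ lie in a single translate of $E$. Their preimages therefore lie on a single local leaf, whose graph parametrization we denote by $\Psi_v$. By (F1),
\[
H^{-1}(y(z)+v)=\Psi_v(z')\qquad\text{with }|z'-z|\le C|v|^\theta .
\]
The conjugacy equation for $w_m$ gives
\[
\ell\big(y(z)\big)=\ell_mH_0\big(w_m\Psi_v(z')\big)+\ell_mh\big(\rho(w_m)(y(z)+v)\big)+c_{m,v},
\]
where $c_{m,v}$ does not depend on $z$.

By (F2), all derivatives of positive order of the maps $H_0\circ w_m\circ\Psi_v$ are bounded uniformly in $m$ and $v$. For $|v|\le r_m$, replacing $z'$ by $z$ thus causes an error $O(|\ell_m|r_m^\theta)$, and $r_m^\theta\le T_m^{-\tau_1}$. Now average over $v$ with density $\varphi_m$, and apply Lemma \ref{L:mix} to the second term. With a suitable constant $c_m$, the function
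\[
u_m(z)=c_m+\int\varphi_m(v)\,\ell_mH_0\big(w_m\Psi_v(z)\big)\,dv
\]
satisfies, by \eqref{eq:lm} and \eqref{eq:const},
\[
\|H_\ell\circ\Psi_0-u_m\|_{C^0}\le CT_m^{-\tau_1/2},\qquad \|Du_m\|_{C^{k-1}}\le C_kT_m^{2\e}\quad\text{for every }k\ge1 .
\]

We have $T_{m+N}=T_m^{\Lambda^N}$. Interpolation between $C^0$ and $C^k$ gives
\[
\|u_{m+N}-u_m\|_{C^j}\le C_{k}\,T_m^{-(1-j/k)\tau_1/2+2\e\Lambda^Nj/k}\qquad(j\le k).
\]
For any given $j$, the exponent is negative when $k$ is large. So $u_m$ converges to $H_\ell\circ\Psi_0$ in every $C^j$. All the bounds are uniform in the leaf, which completes the proof.
\end{proof}

\begin{proposition}\label{P:R}
The eigenvalue $z_0$ does not occur on $R$.
\end{proposition}

\begin{proof}
Suppose that it does, and recall that $dH_{\ell_*}$ vanishes at $x_*$. Fix $x_0\in O$, and put $\varrho_m=T_m^{-\tau_1/(N+2)}$. The functions
\[
h_m=\max\{0,\ \varrho_m-d(\,\cdot\,,H(x_*))\}
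\]
have bounded H\"older norms. Their integrals are comparable to $\varrho_m^{N+1}$, which is much larger than $T_m^{-\tau_1}$. Apply Lemma \ref{L:mix} to $h_m$ with $y=H(x_0)$. It yields points $x_m\to x_0$ such that $d(w_mx_m,x_*)\le C\varrho_m^\theta$. Since $H_{\ell_*}$ is smooth,
\begin{equation}\label{eq:upper}
|d_{w_mx_m}H_{\ell_*}|\le C\varrho_m^\theta=CT_m^{-4\e}.
\end{equation}

On the other hand, by \eqref{eq:slow} and Lemma \ref{L:cones}(iv), there are unit vectors $e_m\in E$ with $|\ell_*\bar w_me_m|\ge cT_m^{-2\e}$. Since $x_m\to x_0\in O$, there are bounded vectors $v_m\in T_{x_m}M$ with $\Phi v_m=e_m+L$.

The map $\Phi$ sends $T\cW$ into $(E+L)/L$ and $E^u_g$ into $(V^u+L)/L$. These two spaces are complementary, because $L=(L\cap E)\oplus(L\cap V^u)$ by Lemmas \ref{L:split} and \ref{L:cones}(i). We may therefore replace $v_m$ by its component in $T\cW$ along $E^u_g$. Then $|Dw_m\,v_m|\le C$, and by \eqref{eq:Phi},
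\[
|dH_{\ell_*}(Dw_m\,v_m)|=|\ell_*\bar w_me_m|\ge cT_m^{-2\e}.
\]
This contradicts \eqref{eq:upper} for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Propositions \ref{P:L} and \ref{P:R} contradict the choice of $z_0$. So $L=0$, which means that $H$ is $C^\infty$. By the area formula, the $a$-invariant measure $H^{-1}_*\mathrm{Leb}$ has the continuous density $|\det DH|$ with respect to a Riemannian volume. The Anosov diffeomorphism $a$ is transitive, being conjugate to a hyperbolic affine map. By (F6), the density is positive everywhere. Hence $H$ is a $C^\infty$ diffeomorphism.
\end{proof}

\section{Nilpotent actions: Proof of Theorems B and C}\label{S6}

We recall two classical results.

\begin{theorem}[Franks, Manning \cite{Fr,Ma}]\label{T:FM}
An Anosov diffeomorphism of $\T^N$ is conjugate to a hyperbolic affine map by a homeomorphism homotopic to the identity.
\end{theorem}

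\begin{theorem}[Adler, Palais \cite{AP}]\label{T:AP}
A homeomorphism of $\T^N$ that conjugates a hyperbolic affine map to an affine map is itself affine.
\end{theorem}

\begin{proof}[Proof of Theorem B]
If $\Gamma$ is virtually nilpotent, then a power of the Anosov element lies in a normal nilpotent subgroup, and so generates a subnormal subgroup. In both cases of the theorem we thus have an Anosov element $a$ and a series
\[
\langle a\rangle=\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_k=\Gamma .
\]
Let $H$ be given by Theorem \ref{T:FM} for $\alpha(a)$, and put $\rho'=H\alpha H^{-1}$. We argue as in \cite[Theorem C]{HSW}. Suppose that $\rho'(\Gamma_i)$ consists of affine maps, and let $\gamma\in\Gamma_{i+1}$. Then $\rho'(\gamma)$ conjugates $\rho'(a)$ to the affine map $\rho'(\gamma a\gamma^{-1})$, so it is affine by Theorem \ref{T:AP}. By induction $\rho'$ is an affine action. Its linear part is the action of $\alpha$ on homology, so Theorem A applies.
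\end{proof}

\begin{proof}[Proof of Corollary B.2]
Choose a series as above with $\rho(a)$ hyperbolic. Each $\Gamma_i$ is finitely generated. For a $C^1$-small perturbation $\alpha$, the map $\alpha(a)$ is Anosov, and structural stability gives $H$ close to the identity with $H\alpha(a)H^{-1}=\rho(a)$. By the preceding proof, $H$ is a $C^\infty$ diffeomorphism and $\rho'=H\alpha H^{-1}$ is affine with linear part $\rho$.

It remains to show that $\rho'$ fixes $0$. Suppose that $\rho'(\Gamma_i)$ does, and let $\gamma$ belong to a fixed finite generating set of $\Gamma_{i+1}$. Since $\gamma^{-1}a\gamma\in\Gamma_i$, the point $\rho'(\gamma)0$ lies in the finite set of fixed points of $\rho(a)$. It is close to $0$, so it equals $0$. By induction, $\rho'=\rho$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Pass to a finite index subgroup such that $G$ is connected and $\Gamma$ acts on some irreducible quotient $p:\Q^N\to Q$ by $\gamma\mapsto X^{n(\gamma)}$, where $n:\Gamma\to\Z$ is a homomorphism. Identify $p(\Z^N)$ with $\Z^d$. Then $X\in\GL(d,\Z)$ is hyperbolic.

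There is also an equivariant embedding $\iota:Q\to\Q^N$. This is clear in the completely reducible case. In the nilpotent case, $G$ is the direct product, over $\Q$, of a torus and a unipotent group $U$, and $U$ acts trivially on $Q$. The isotypic component of $\Q^N$ of type $Q$ for the torus contains nonzero $U$-fixed vectors, and these form a sum of copies of $Q$.

By Schur's lemma, we may assume that $p\iota$ is either $\id$ or $0$. We use a map of the form
\[
H(y)=y+\iota\,\psi(py),
\]
where $\psi:\T^d\to\R^d$ is continuous but not $C^\infty$.

\smallskip\noindent\emph{Case $p\iota=\id$.} Let $f$ be a $C^\infty$-small perturbation of $X$ that fixes $0$ and has different eigenvalues there. Let $\id+\psi$ be the conjugacy from $f$ to $X$ given by structural stability. It is not $C^\infty$: otherwise (F6) would make it a diffeomorphism, as in the proof of Theorem A. In the invariant splitting $\R^N=\iota\R^d\oplus\ker p$, the lift of $H$ is $(\id+\psi)\times\id$. So $H$ is a homeomorphism, and $H^{-1}\gamma H$ lifts to the smooth map $f^{n(\gamma)}\times(\gamma|\ker p)$.

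\smallskip\noindent\emph{Case $p\iota=0$.} We follow de la Llave's construction \cite{Ll}. Take an unstable vector $e\neq0$ of $X$, an integer covector $\eta\ne0$, a small $t\neq0$, and set
\[
\psi(x)=t\sum_{k\ge0}\cos(2\pi\eta X^kx)\,X^{-k-1}e .
\]
The frequencies $\eta X^k$ grow exponentially and the coefficients decay at most exponentially, so $\psi$ is not $C^\infty$. However, $X\psi-\psi\circ X=t\cos(2\pi\eta x)e$. The map $H$ has inverse $y\mapsto y-\iota\psi(py)$, and
\[
H^{-1}\gamma H(y)=\gamma y+\iota\big(X^{n(\gamma)}\psi-\psi\circ X^{n(\gamma)}\big)(py).
\]
By telescoping, this map is smooth, and it tends to $\gamma$ in $C^\infty$ as $t\to0$.

\smallskip
In both cases $H^{-1}\Gamma H$ is a smooth action arbitrarily close to the linear one, and $H$ is not $C^\infty$. By Theorem \ref{T:AP}, any other conjugacy to an affine action is the composition of $H$ with an affine map. So it is not $C^\infty$ either.
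\end{proof}

\end{document}
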